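# Eigenvector overlaps of generalized Wigner matrices at all ranks and all energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the joint fluctuations of the overlaps $u_k^*Au_l$ of a generalized Wigner matrix, with no restriction on the indices or on the deterministic observables. They are those of explicit quadratic forms in independent Gaussian vectors. In particular, the mass of any eigenvector on a subspace of dimension $r$ satisfies a central limit theorem if and only if $\min(r,N-r)\to\infty$. For $r\asymp N$ the variance differs in general from the Haar value, and we compute it from the energy and the variance profile. The proof uses neither Dyson Brownian motion nor moment matching.

## 1. Introduction

### 1.1 Setting

Let $H=(h_{ab})$ be an $N\times N$ Hermitian matrix whose entries $h_{ab}$, $a\le b$, are independent and centred. Define matrices $S,S'$ by $s_{ab}=\mathbb E|h_{ab}|^2$ and $s'_{ab}=1_{a\ne b}\,\mathbb Eh_{ab}^2$. We assume
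$$
S\mathbf 1=\mathbf 1,\qquad s_{ab}\le \frac{C_0}N,\qquad \|S|_{\mathbf 1^\perp}\|\le 1-c_0,\qquad \mathbb E|h_{ab}|^p\le C_p\,s_{ab}^{p/2}\quad(p\ge1).\tag{1.1}
$$
Either $H$ is real ($\beta=1$), or it is complex and $\|S'\|\le1-c_0$ ($\beta=2$). Some such condition is needed to separate the two symmetry classes; the usual one is $S'=0$.

Generalized Wigner matrices have $s_{ab}\ge c_0/N$, which implies the spectral gap in (1.1). We also allow vanishing variances, as in periodic band matrices of width proportional to $N$.

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues. Let $u_1,\dots,u_N$ be orthonormal eigenvectors, real if $\beta=1$, multiplied by independent uniform signs ($\beta=1$) or phases ($\beta=2$). Let $\gamma_k$ be the $(k-\frac12)/N$ quantile of the semicircle law.

We write $\|A\|$ for the operator norm, $\|A\|_2=(\operatorname{tr}AA^*)^{1/2}$, $d_A=(A_{aa})_a$, and $x\cdot y=\sum_ax_ay_a$. Put
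$$
\mathcal A=\{A\in\mathbb C^{N\times N}:\operatorname{tr}A=0,\ \|A\|_2\le1\},\qquad p_{kl}(A)=N\,u_k^*Au_l .
$$

### 1.2 Previous results

* Benigni and Lopatto [BL1, Theorem 1.2] proved a CLT for $u_k^*Pu_k$ for generalized Wigner matrices and every $k$, when $P$ is a projection of rank $N^\varepsilon\le r\le N^{1-\varepsilon}$.
* For Wigner matrices (constant variance profile) and bulk indices, Cipolloni, Erdős and Schröder [CES2, CES3] proved the CLT for $p_{kk}(A)$ when $\|A\|\le N^{-\varepsilon}\|A\|_2$. Benigni and Cipolloni [BC] obtained joint and off-diagonal versions in the bulk.
* For Wigner matrices and $\min(k,N-k)\le N^{1-\tau}$, Benigni, Chen, Lopatto and Xie [BCLX] proved the CLT when $\|A\|_2^2\ge N^{1-\delta(\tau)}\|A\|^2$. They left open the regime between edge and bulk, and general observables of lower rank.
* Benigni and Lopatto [BL2] recently proved joint normality of finitely many eigenvector projections of generalized Wigner matrices at all energies. For smooth entry distributions they allow a growing number of projections, below $N^{1/2}$.
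* The optimal *size* of overlaps is known in increasing generality [CES1, CES3, ADXY, CEH, ER]. Most recently, Erdős, Henheik and Riabov [EHR] treated correlated mean-field matrices throughout the spectrum, leaving the distribution open. It was observed in [ADXY] that the profile affects the covariance structure for full-rank observables.

### 1.3 New results

Let $\mathrm U_q$ be the Chebyshev polynomials of the second kind. For $E,E'\in[-2,2]$ and $|x|<1$ put
$$
\Theta_{E,E'}(x)=\sum_{q\ge0}\mathrm U_q(\tfrac E2)\mathrm U_q(\tfrac{E'}2)x^q=\frac{1-x^2}{(1-x^2)^2-EE'x(1+x^2)+(E^2+E'^2)x^2}.
$$
If $E=2\cos\theta$ and $E'=2\cos\theta'$, the denominator equals $\prod_\pm|1-xe^{i(\theta\pm\theta')}|^2$. Hence $\Theta$ is smooth and comparable to $1$ for $|x|\le1-c_0$.

For traceless $A$ we have $d_A\perp\mathbf 1$, so we may define
$$
A^{kl}=A+\operatorname{diag}\Big(\big(\Theta_{\gamma_k,\gamma_l}(S)^{1/2}-1\big)d_A\Big),
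$$
where $S$ is restricted to $\mathbf 1^\perp$. Since $\Theta(0)=1$ and the rows of $S$ have Euclidean norm $O(N^{-1/2})$,
$$
\operatorname{tr}A^{kl}=0,\qquad \|A^{kl}\|_2\asymp\|A\|_2,\qquad \|A^{kl}-A\|\lesssim N^{-1/2}\|A\|_2.\tag{1.2}
$$
Let $g_1,\dots,g_N$ be independent standard Gaussian vectors in $\mathbb R^N$ ($\beta=1$) or $\mathbb C^N$ ($\beta=2$), with $\mathbb Eg_kg_k^*=I$.

**Theorem 1.** There is an absolute constant $c>0$ such that for every $n$, all indices $k_j,l_j$ and all $A_j\in\mathcal A$,
$$
\Big|\mathbb E\prod_{j=1}^np_{k_jl_j}(A_j)-\mathbb E\prod_{j=1}^ng_{k_j}^*A_j^{k_jl_j}g_{l_j}\Big|\le CN^{-c}.
$$
Here $C$ depends only on $n$ and the constants in (1.1).

**Theorem 2.** Let $A\ne0$ be traceless and Hermitian, and real if $\beta=1$. For any $k$ put
$$
\sigma^2=\frac2\beta\|A^{kk}\|_2^2=\frac2\beta\Big[\sum_{a\ne b}|A_{ab}|^2+d_A\cdot\frac{1+S}{(1-S)\big((1+S)^2-\gamma_k^2S\big)}\,d_A\Big].
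$$
Then, for an absolute constant $c>0$, the Wasserstein-1 distance satisfies
$$
d_{\mathrm W}\big(p_{kk}(A)/\sigma,\ \mathcal N(0,1)\big)\le C\Big(\frac{\|A\|}{\|A\|_2}+N^{-c}\Big).
$$
Along any sequence $(k_N,A_N)$, the variable $p_{kk}(A)/\sigma$ converges in law to $\mathcal N(0,1)$ if and only if $\|A\|/\|A\|_2\to0$. In that case all moments converge.

**Corollary 3.** Let $P$ be an orthogonal projection of rank $1\le r<N$, real if $\beta=1$. Put $r_*=\min(r,N-r)$, and let $\sigma$ correspond to $A=P-r/N$. For arbitrary $k=k_N$,
$$
\frac N\sigma\Big(u_k^*Pu_k-\frac rN\Big)\longrightarrow\mathcal N(0,1)
$$
in law and in moments if and only if $r_*\to\infty$. The Wasserstein distance is $O(r_*^{-1/2}+N^{-c})$, and $\sigma^2=\frac2\beta r_*(1+O(r_*/N))$.

This removes both restrictions on $r$ in [BL1]. Even for Wigner matrices, the theorems settle the two cases left open in [BCLX] and give the joint law at all energies.

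For $r\asymp N$ the variance is not universal. Split the coordinates into two equal blocks, and take $s_{ab}=3/(2N)$ within blocks and $s_{ab}=1/(2N)$ between them. The variance of the mass on one block is then asymptotically $\Theta_{E,E}(\frac12)$ times the Haar value. This factor is $4/3$ at the centre of the spectrum and $12$ at the edge.

The exponent $c$ is small and has not been optimized. We do not improve the nearly optimal rate of [BL2] for finitely many projections with smooth entries.

### 1.4 Method

The main step (Section 5) is a single integration by parts in the entries of $H$. It shows that the law of the eigenvectors is almost invariant under rotating $u_k$ towards a nearby $u_l$. This gives a Wick formula, which reduces overlap moments to traces of products of mesoscopic spectral averages. These traces are computed in Section 3.

Several ideas come from earlier work:

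* Local rotation invariance is a familiar physics heuristic [FK], and the rotation generators appear in [BY].
* Non-Gaussian integration by parts goes back to [KKP]. A related route to eigenvalue universality is taken in [BH].
* Section 3 uses characteristics, as in [B, CEH], and chains of $\operatorname{Im}G$ with traceless observables, as in [CES1, CES3, CEH]. Here only the spectral parameters move, while $H$ stays fixed.
* The gap cutoff in Section 5 is from [TV].

## 2. Preliminaries

We write $X\prec Y$ if $\mathbb P(|X|>N^\varepsilon Y)\le N^{-D}$ for all fixed $\varepsilon,D>0$ and large $N$, uniformly in deterministic parameters such as indices, spectral parameters and observables. Events of probability $1-O(N^{-D})$ for every $D$ are called overwhelming. All variables that we integrate are polynomially bounded in $N$ and $\|H\|$. Hence $\prec$ passes to moments and to integrals over parameters.

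Let $G(z)=(H-z)^{-1}$. Let $m(z)$ be the Stieltjes transform of the semicircle law, so that $z=-m-1/m$. For $z=E+i\eta$ with $\eta>0$, set
$$
\rho=\operatorname{Im}m,\qquad t=\eta/\rho=|m|^{-2}-1,\qquad K=N\eta\rho,\qquad \kappa=\big||E|-2\big| .
$$
For bounded $z$ it is standard that $|m|\asymp1$ and
$$
\rho\asymp\sqrt{\kappa+\eta}\quad(|E|\le2),\qquad \rho\asymp\eta/\sqrt{\kappa+\eta}\quad(|E|\ge2).\tag{2.1}
$$
Consequently $\operatorname{dist}(z,[-2,2])\gtrsim t^2$ and $|z+2m|\asymp\rho+t$.

Put $\hat k=\min(k,N+1-k)$ and $\Delta_k=N^{-2/3}\hat k^{-1/3}\ge1/N$. Then $2-|\gamma_k|\asymp(\hat k/N)^{2/3}$ and $\gamma_{k+1}-\gamma_k\asymp\Delta_k$.

Our only input from random matrix theory is the local law with rigidity [EKYY, Theorems 2.3 and 7.6]. Under (1.1), for bounded $z$ with $\eta\ge N^{-1+\varepsilon}$,
$$
G_{ab}-m\delta_{ab}\prec\sqrt{\frac\rho{N\eta}}+\frac1{N\eta},\qquad \lambda_k-\gamma_k\prec\Delta_k,\qquad u_k(a)\prec N^{-1/2}.\tag{2.2}
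$$
The last bound is the usual consequence of the first. By rigidity, every interval of length $1/N$ contains $\prec1$ eigenvalues. Therefore, simultaneously for all $w\in\mathbb C$ and $r>0$,
$$
\sum_j(|\lambda_j-w|+r)^{-q}\prec N^q+r^{-q},\qquad q=1,2.\tag{2.3}
$$

Let $\tilde H$ be an independent copy of $H$, and let $\tilde{\mathbb E}$ denote expectation over $\tilde H$ only. For $Y,Y'$ independent of $\tilde H$,
$$
\tilde{\mathbb E}\operatorname{tr}\tilde HY\tilde HY'=\sum_{a,b}s_{ab}Y_{bb}Y'_{aa}+\sum_{a,b}s'_{ab}Y_{ba}Y'_{ba}.\tag{2.4}
$$
The second sum is $O(\|Y\|_2\|Y'\|_2/N)$. The first is symmetric in $Y,Y'$ and equals
$$
\frac1N\operatorname{tr}Y\operatorname{tr}Y'+\sum_aY_{aa}\operatorname{tr}(Y'S_a),\qquad S_a=\operatorname{diag}\big(s_{ab}-\tfrac1N\big)_b .\tag{2.5}
$$
Each $S_a$ is traceless, with $\|S_a\|_2\lesssim N^{-1/2}$.

Let $\mathcal H_{ab}$ be the space of real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices supported on $\{(a,b),(b,a)\}$. Write $\partial_V$ for the derivative in direction $V$, and define
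$$
D^r_{ab}f=\sup_{V\in\mathcal H_{ab},\,\|V\|\le1}|\partial_V^rf|,\qquad \bar D^r_{ab}f=\sup_{U\in\mathcal H_{ab},\,\|U\|\le N^{-1/2+\varepsilon}}D_{ab}^rf(H+U).
$$
Here $\varepsilon>0$ is arbitrarily small, and its powers will be absorbed in $\prec$. By the mean value theorem,
$$
\bar D^r_{ab}f\le D^r_{ab}f+CN^{-1/2+\varepsilon}\bar D_{ab}^{r+1}f.\tag{2.6}
$$

**Lemma 4.** Let $\mathcal V=\mathcal V(H)$ be a matrix-valued $C^2$ function whose derivatives of order at most two are polynomially bounded in $N$ and $\|H\|$. For every $D$,
$$
\big|\mathbb E\operatorname{tr}H\mathcal V-\mathbb E\operatorname{tr}\tilde H\partial_{\tilde H}\mathcal V\big|\lesssim N^{-3/2+3\varepsilon}\sum_{a,b}\mathbb E\,\bar D_{ab}^2\mathcal V_{ab}+N^{-D}.
$$

*Proof.* Fix $a,b$. Let $U,\tilde U$ be the components of $H,\tilde H$ in $\mathcal H_{ab}$, and let $H^0=H-U$. By independence and centring,
$$\mathbb E\,\tilde h_{ba}\partial_{\tilde H}\mathcal V_{ab}(H)=\mathbb E\,\tilde h_{ba}\partial_{\tilde U}\mathcal V_{ab}(H).$$
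Expand $h_{ba}\mathcal V_{ab}(H)$ to first order at $H^0$, and $\tilde h_{ba}\partial_{\tilde U}\mathcal V_{ab}(H)$ to order zero. The main terms have equal expectations. On the overwhelming event $|h_{ab}|,|\tilde h_{ab}|\le N^{-1/2+\varepsilon}$, both remainders are $O(N^{-3/2+3\varepsilon}\bar D^2_{ab}\mathcal V_{ab})$. Sum over $a,b$. ∎

## 3. Mesoscopic chains

Fix $\delta\in(0,1/10]$. For $\tau\in[0,1]$, let $\mathcal D(\tau)$ be the set of $z$ in the upper half-plane with
$$
|z|\lesssim1,\qquad \rho\gtrsim N^{-1/3},\qquad K\gtrsim N^\delta,\qquad t\gtrsim\tau .
$$
An estimate *holds on* $\mathcal D(\tau)$ if it holds uniformly for every fixed choice of these implicit constants. With this convention, $\mathcal D(\tau)$ is stable under the following operations, by (2.1) and Harnack's inequality:

* moving $z$ by at most $\eta/2$;
* increasing $\eta$ within a bounded range;
* following the characteristic $z^s$ defined by $m(z^s)=e^{-s}m(z)$, for $0\le s\le1$.

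Along the characteristic,
$$
\partial_sz^s=z^s+2m(z^s),\qquad \rho(z^s)=e^{-s}\rho(z),\qquad t(z^s)\asymp t(z)+s.\tag{3.1}
$$
Since $t=K/(N\rho^2)\gtrsim1/N$, we have $\mathcal D(0)=\mathcal D(1/N)$.

Define $\Gamma(z)=\rho^{-1}\operatorname{Im}G(z)=t\,|H-z|^{-2}$. By (2.2), $\Gamma_{aa}-1\prec K^{-1/2}$ on $\mathcal D(0)$. For $A_j\in\mathcal A$ put
$$
F=\operatorname{tr}\big(\Gamma(z_1)A_1\cdots\Gamma(z_n)A_n\big),\qquad
\mu=\operatorname{tr}(A_1\cdots A_n)+1_{n=2}\sum_{q\ge1}v_q(z_1)v_q(z_2)\,d_{A_1}\cdot S^qd_{A_2},
$$
where $v_q=\operatorname{Im}(m^{q+1})/\operatorname{Im}m=\sum_{j=0}^qm^j\bar m^{q-j}$. By the spectral gap, $\mu$ is bounded and Lipschitz in the values $m(z_j)$. On $[-2,2]$ we have $v_q(E+i0)=(-1)^q\mathrm U_q(E/2)$.

**Proposition 5.** There is $c_2>0$, depending only on $\delta$, such that $F-\mu\prec N^{-c_2}$ on $\mathcal D(0)$ for every fixed $n$.

### 3.1 Large scales

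**Lemma 6.** There is an absolute constant $c_1>0$ such that, with $\tau_0=N^{-c_1}$, we have $F-\mu\prec\tau_0$ on $\mathcal D(\tau_0)$ for every fixed $n$.

*Proof.* **Step 1: one or two resolvents.** Let $w_1,w_2$ be bounded with $|\operatorname{Im}w_j|\ge\tau_0^3$, and write $G_j=G(w_j)$, $m_j=m(w_j)$. Let $\|A\|_2,\|B\|_2\le1$, with no trace condition. In this step we suppress factors $\tau_0^{-C}$ with $C$ absolute, and write $X\approx Y$ for $X-Y\prec N^{-1/2}$.

Take $\mathcal V=G_1A$ or $\mathcal V=G_1AG_2B$. Since $\partial_VG=-GVG$, both $D^r_{ab}\operatorname{tr}\mathcal V$ and $D_{ab}^{r-1}\mathcal V_{ab}$ are bounded by sums of products of $r$ entries $|Y_{cd}|$. In each product the symbols $a$ and $b$ occur $r$ times each as indices. Thus, for odd $r$, some entry has indices $ab$ or $ba$; we call such an entry off-diagonal.

Every $Y$ is a product of resolvents and observables, so $\|Y\|\lesssim1$ and $\|Y\|_2\lesssim\sqrt N$. At least one $Y$ contains an observable, and it has $\|Y\|_2\lesssim1$. So each product is $O(1)$ for every $H$. By Cauchy–Schwarz, as a function of $(a,b)$ it has

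* root mean square $O(N^{-1/2})$ for every $r$;
* root mean square $O(N^{-1})$ for $r=1$;
* mean $O(N^{-1})$ for $r=3$.

Let $Z=\operatorname{tr}\mathcal V$, and let $Z^{ab}$ be its value after resampling $h_{ab}$. Taylor expansion with third-order remainder gives $\sum_{a\le b}|Z-Z^{ab}|^2\prec N^{-1}$. The moment Efron–Stein inequality [BBLM] states that, for $p\ge2$,
$$\|Z-\mathbb EZ\|_{L^p}\lesssim_p\Big\|\Big(\sum_{a\le b}|Z-Z^{ab}|^2\Big)^{1/2}\Big\|_{L^p}.$$
Hence $Z\approx\mathbb EZ$. Lemma 4, with (2.6) applied twice, gives $\mathbb E\operatorname{tr}H\mathcal V\approx\mathbb E\operatorname{tr}\tilde H\partial_{\tilde H}\mathcal V$. In evaluating the right side, the second sum in (2.4) is $\approx0$.

For $\mathcal V=G_1A$, put $y_b=(G_1)_{bb}-m_1\prec N^{-1/2}$. Using $HG_1=1+w_1G_1$, we get
$$
\mathbb E\operatorname{tr}(G_1-m_1)A\approx m_1\,\mathbb E\sum_a(Sy)_a(G_1A)_{aa}.
$$
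Taking $A$ diagonal gives $\|(1-m_1^2S)\mathbb Ey\|_2\approx0$. Since $1-|m_1|^2\gtrsim\tau_0^3$, it follows that $\|\mathbb Ey\|_2\approx0$. By concentration, $d\cdot y\approx0$ for every deterministic unit vector $d$. Hence $(Sy)_a\prec N^{-1}$. For general $A$ we have $\sum_a|(G_1A)_{aa}|\lesssim\sqrt N$, and so
$$
\operatorname{tr}G_1A\approx m_1\operatorname{tr}A.\tag{3.2}
$$

For $\mathcal V=G_1AG_2B$, put $L(B)=\mathbb E\operatorname{tr}\mathcal V$. The same identity reads
$$
m_2\operatorname{tr}AB+w_1L(B)\approx-\mathbb E\sum_{a,b}s_{ab}\Big[(G_1)_{bb}\mathcal V_{aa}+(G_1AG_2)_{bb}(G_2B)_{aa}\Big].
$$
By (3.2), $\sum_bs_{ab}(G_1)_{bb}-m_1$ and $\sum_as_{ab}(G_2B)_{aa}-m_2(Sd_B)_b$ are $\prec N^{-1}$. Therefore
$$L\big(B-m_1m_2\operatorname{diag}(Sd_B)\big)\approx m_1m_2\operatorname{tr}AB.$$
Apply this with $B+\sum_{q\ge1}(m_1m_2)^q\operatorname{diag}(S^qd_B)$ in place of $B$. We obtain
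$$
\operatorname{tr}G_1AG_2B\approx m_1m_2\operatorname{tr}AB+\sum_{q\ge1}(m_1m_2)^{q+1}d_A\cdot S^qd_B.\tag{3.3}
$$

**Step 2: $n=1,2$.** Let $\mathcal C$ be the positively oriented curve at distance $c\tau_0^2$ from $[-2,2]$, where $c$ is small. With overwhelming probability it encloses the spectrum and has distance $\gtrsim\tau_0^2$ from it.

Estimates (3.2) and (3.3) extend to the points of $\mathcal C$ with $|\operatorname{Im}w|<\tau_0^3$. Indeed, the error is holomorphic and polynomially bounded on a disc of radius $c\tau_0^2/2$ about such a point. By a net argument, it satisfies the stated bound on all but a fraction $O(\tau_0)$ of the boundary circle. The logarithm of its modulus is subharmonic, so the bound holds at the centre. For (3.3), do this one variable at a time.

For $z\in\mathcal D(\tau_0)$, the map
$$
f\mapsto-\frac1{2\pi i}\oint_{\mathcal C}\frac{t(z)f(w)\,dw}{(w-z)(w-\bar z)}
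$$
sends $G$ to $\Gamma(z)$ and $m^{q+1}$ to $v_q(z)$. Its kernel is $O(\tau_0^{-3})$. Choosing $c_1\le1/16$ small enough, we get $F-\mu\prec N^{-1/4}$ for $n=1,2$. For $n=1$ no trace condition is needed.

**Step 3: $n\ge3$.** The case $n=1$ gives $x^*(\Gamma-1)y\prec N^{-1/4}$ for deterministic unit vectors $x,y$. By singular value decomposition, $\|A(\Gamma-1)B\|_2\prec N^{-1/4}$ for $A,B\in\mathcal A$.

Replace the factors $\Gamma(z_j)$ in $F$ by $1$, in order. Each error has the form $\operatorname{tr}(A_{j-1}(\Gamma(z_j)-1)A_jR)$, where $A_0=A_n$ and $R$ contains at least one observable. We have $\|\Gamma\|\prec\tau_0^{-3}$, and $\|\Gamma(z)^{1/2}A\Gamma(z')^{1/2}\|_2\prec1$ by the case $n=2$. The remaining factors $\Gamma$ in $R$ are consecutive in the chain, so $\|R\|_2\prec\tau_0^{-3}$. Each error is therefore $\prec N^{-1/4}\tau_0^{-3}\le\tau_0$. ∎

### 3.2 Propagation to small scales

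Put $c_2=\frac18\min(c_1,\delta)$.

**Lemma 7.** Let $\tau\le\tau_0$, and let $\Lambda,\Xi\in[1,N]$ be deterministic. Suppose that on $\mathcal D(\tau)$, for all $A\in\mathcal A$,
$$
\|\Gamma(z)^{1/2}A\Gamma(z')^{1/2}\|_2\prec\Lambda,\qquad \operatorname{tr}\Gamma(z)A\prec\Xi.\tag{3.4}
$$
Then $F-\mu\prec N^{-c_2}M$ on $\mathcal D(\tau)$, where $M=\Lambda^{n+1}\Xi^n$.

*Proof.* **Step 1: words.** A *letter* is one of $G(z),G(z)^*,\Gamma(z)$ with $z\in\mathcal D(\tau)$. Its *value* is $m,\bar m,1$, respectively. Its *weight* $\nu$ is $t^{-1/2}$ for the two resolvents and $\rho^{-1}t^{-1/2}$ for $\Gamma$. All weights are $O(\sqrt N)$.

A *long word* is an alternating product $XA\cdots A'X'$ of letters and $q\ge1$ elements of $\mathcal A$. A *word* is a letter or a long word.

Let $B\in\mathcal A$. We claim that a letter $X$ with value $x$ and weight $\nu$ satisfies
$$
X_{ab}\prec1,\qquad \|X\|_2+|\operatorname{tr}(X-x)|\prec\sqrt N\nu,\qquad \operatorname{tr}XB\prec\Xi,\tag{3.5}
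$$
and that a long word $Y$ whose end letters have weights $\nu,\nu'$ satisfies
$$
\begin{gathered}
Y_{ab}\prec\Lambda^q,\qquad \|Y\|_2\prec\Lambda^q\nu\nu',\qquad \|d_Y\|_2\prec\Lambda^q\min(\nu,\nu'),\\
\operatorname{tr}YB\prec\Lambda^{q+1},\qquad \operatorname{tr}Y\prec\Lambda^q\,\Xi\,\nu\nu'.
\end{gathered}\tag{3.6}
$$

Let $\hat\Gamma=C\sum_j\Gamma(E+i2^j\eta)$, summed over the $O(\log N)$ integers $j\ge0$ with $2^j\eta\le C$. Then $\hat\Gamma_{aa}\prec1$, and the first bound in (3.4) holds with $\hat\Gamma$ in place of $\Gamma$. When $\|H\|\le3$, the spectral theorem gives $|X|\le\hat\Gamma$ and $|X|^2\le\nu^2\hat\Gamma$. Thus each letter can be written as
$$
X=\hat\Gamma^{1/2}R\hat\Gamma^{1/2}=\nu R'\hat\Gamma^{1/2}=\nu\hat\Gamma^{1/2}R',\qquad \|R\|,\|R'\|\le1 .
$$
Use the first form for interior letters, and the appropriate form for each end letter. Every observable then sits in a block $\hat\Gamma^{1/2}A\hat\Gamma'^{1/2}$ of Hilbert–Schmidt norm $\prec\Lambda$. For $\|d_Y\|_2$, use the weighted form at one end and $\|\hat\Gamma^{1/2}e_a\|\prec1$ at the other. Together with (2.2), this proves all the claims except two: $\operatorname{tr}XB$ for a resolvent $X$, and $\operatorname{tr}Y$ for $q=1$.

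For these two we may assume by linearity that the observable $A$ is Hermitian. Put $f(z)=\operatorname{tr}G(z)A$, so that $\operatorname{Im}f\prec\Xi\rho$. The gradient estimate for harmonic functions on a disc of radius $\eta/2$ gives $f'\prec\Xi\rho/\eta$. By (3.2), $f(E+i)\prec1$, so vertical integration gives $f\prec\Xi$.

Next let $h=|z-\bar z'|$ and $\hat\rho=\rho(E+ih)$. The path $z\to E+ih\to E'+ih\to z'$ lies in $\mathcal D(\tau)$, and $\rho\lesssim\hat\rho$ along it. Also $h/\hat\rho\gtrsim\max(t,t')$, since $t$ increases with $\eta$. Integrating $f'$ along the path, and using the bound on $\operatorname{Im}f$, gives
$$|f(z)-f(z')|+|f(z)-f(\bar z')|\prec\Xi\hat\rho .$$
If $|z-z'|\ge\eta/2$, then $|z-z'|\ge h/5$. Otherwise we use the bound on $f'$ directly. In either case, the divided differences of $f$ at $(z,z')$ and $(z,\bar z')$ are $\prec\Xi/\max(t,t')$. The resolvent identity and $\Gamma=(G-G^*)/(2i\rho)$ now give the last bound in (3.6).

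**Step 2: derivatives.** Let $F_s$ be the chain evaluated at $z_1^s,\dots,z_n^s$, for $0\le s\le\tau_0$. Put
$$
T=s+N^{-1},\qquad \Omega=T^{-1/2}+N^{-\delta/2}T^{-1}.
$$
Then $t(z_j^s)\gtrsim T$, $\Omega\gtrsim1$, and $\int_0^{\tau_0}\Omega\,ds\prec N^{-4c_2}$. Telescoping gives
$$
\partial_V^r\Gamma=(-1)^rr!\sum_{q=0}^r(G^*V)^q\,\Gamma\,(VG)^{r-q}.\tag{3.7}
$$
Hence $\partial_V^rF_s/r!$ is a sum of at most $C^r$ terms $\pm\operatorname{tr}(VY_1\cdots VY_r)$, with words $Y_i$ from a fixed finite list. At each differentiated position, exactly one of the resulting letters is $\Gamma$, while two are ends of long words. Therefore:

$(*)$ *In each term, some long word has a resolvent as an end letter.*

Let $\mathcal L=\tilde{\mathbb E}\partial_{\tilde H}^2-\partial_H$. We prove four bounds.

**(i)** *$\bar D^r_{ab}F_s\prec M$ for each fixed $r\ge1$.* On one overwhelming event, the entry bounds in (3.5) and (3.6) show that the term of degree $r$ in the Taylor series of $F_s(H+U)$, $U\in\mathcal H_{ab}$, is at most $(CN^\varepsilon\|U\|)^r\Lambda^n$, for all $r\ge1$. This remains true in the complexification of $\mathcal H_{ab}$. The series of this rational function thus converges for $\|U\|\le N^{-2\varepsilon}$, and Cauchy's estimates apply.

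**(ii)** *$N^{-1}\sum_{a,b}(D^1_{ab}F_s)^2\prec M^2\Omega$ and $N^{-3/2}\sum_{a,b}D^1_{ab}F_s\prec M\Omega$.* By the bound on $\|Y\|_2$,
$$\sum_{a,b}(D^1_{ab}F_s)^2\prec M^2\max_j(\rho_jt_j)^{-2}.$$
For the first claim use $N\rho^2t^2=Kt$. For the second use Cauchy–Schwarz and $N^{-1/2}/\rho\lesssim N^{-1/6}$.

**(iii)** *$N^{-3/2}\sum_{a,b}D^3_{ab}F_s\prec M\Omega$.* Each term is a product of three entries, at least one of them off-diagonal. We omit powers of $\Lambda$, which total $\Lambda^n$. Let $Y$ be the word in $(*)$. If its entry is off-diagonal, use
$$\sum_{a,b}|Y_{ab}|\le N\|Y\|_2\prec N^{4/3}/T.$$
Otherwise another word $Y'$ has an off-diagonal entry. Every word satisfies $\|Y'\|_2\prec N^{5/6}T^{-1/2}$, so
$$
\sum_{a,b}|Y_{aa}|\big(|Y'_{ab}|+|Y'_{ba}|\big)\le2\sqrt N\,\|d_Y\|_2\|Y'\|_2\prec N^{4/3}/T .
$$
The remaining entries are $\prec1$. Finally, $N^{-1/6}/T\le\Omega$.

**(iv)** *$(\mathcal L-\partial_s)F_s\prec M\Omega$.* Apply (2.4) and (2.5) to each term $\tilde{\mathbb E}\operatorname{tr}\tilde HY\tilde HY'$, with $Y$ as in $(*)$. Since $\sum_a|Y_{aa}|\le\sqrt N\|d_Y\|_2$,
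$$\sum_aY_{aa}\operatorname{tr}(Y'S_a)\prec MT^{-1/2}.$$
If two positions $i\ne j$ are differentiated, both words are long and $n\ge2$. Then
$$
\frac1N\big(|\operatorname{tr}Y\operatorname{tr}Y'|+\|Y\|_2\|Y'\|_2\big)\prec\frac M{N\rho_it_i\rho_jt_j}=\frac{M}{\sqrt{K_it_iK_jt_j}}\lesssim M\Omega .
$$
If position $j$ is differentiated twice, $Y'$ is a letter, with value $x$ say. Then
$$
\frac1N\big(|\operatorname{tr}Y\operatorname{tr}(Y'-x)|+\|Y\|_2\|Y'\|_2\big)\prec\frac M{t_j\sqrt{K_j}}\lesssim M\Omega .
$$
Only the terms $x\operatorname{tr}Y$ remain. By (3.7), they replace $\Gamma$ at position $j$ by
$$2(m\Gamma G+G^*G+\bar mG^*\Gamma)=2\rho^{-1}\operatorname{Im}(mG^2).$$
Also $-\partial_H\Gamma=\rho^{-1}\operatorname{Im}(G+zG^2)$. By (3.1), the sum of these two expressions is exactly $\partial_s\Gamma(z^s)$. This proves (iv).

**Step 3: moments.** Keep $\mu$ at its value for $s=0$. Let $Z=F_s-\mu$ and $\Phi=|Z|^p$, with $p\ge4$ even. By (ii) and (iv),
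$$
(\partial_s-\mathcal L)\Phi\prec\Omega\,\big(M|Z|^{p-1}+M^2|Z|^{p-2}\big).
$$
Lemma 4 for $\mathcal V=\nabla\Phi$, together with (2.6), gives
$$
\mathbb E\mathcal L\Phi\prec N^{-3/2}\sum_{a,b}\mathbb E D^3_{ab}\Phi+\max_{a,b}\mathbb E\bar D^4_{ab}\Phi+N^{-D}.
$$
Every term of $D^3_{ab}\Phi$ contains a first or third derivative of $F_s$, so (i)–(iii) control the sum. For $\bar D^4_{ab}\Phi$ use (i), which also shows that the perturbation changes $Z$ by at most $N^{-c_2}M$ with overwhelming probability.

Set $y(s)=\mathbb E|Z|^p+(N^{-c_2}M)^p$. By Hölder's inequality,
$$y'(s)\prec\Omega\sum_{r=1}^4M^ry(s)^{1-r/p}.$$
At $s=\tau_0$, Lemma 6 and the Lipschitz continuity of $\mu$ give $Z\prec\tau_0$. Let $y_*=\max_sy(s)^{1/p}\ge N^{-c_2}M$. Integrating from $\tau_0$ yields
$$
y_*^p\prec(N^{-c_2}M)^p+N^{-4c_2}\sum_{r=1}^4M^ry_*^{p-r}\lesssim N^{-c_2}M\,y_*^{p-1}.
$$
Thus $y_*\prec N^{-c_2}M$. Since $p$ is arbitrary, Markov's inequality finishes the proof. ∎

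*Proof of Proposition 5.* Suppose that the first bound of (3.4) holds with $\Lambda=1$ on $\mathcal D(\tau)$. By Lemma 6, this is true for $\tau=\tau_0$. Put $\tau'=N^{-c_2/16}\tau$, and take $z\in\mathcal D(\tau')$ with $t\le\tau$.

With overwhelming probability, $\operatorname{dist}(z,\operatorname{spec}H)\gtrsim t(\rho+t)$. For $t\le\rho$ this follows from $\eta=t\rho$. For $t>\rho$ it follows from $\operatorname{dist}(z,[-2,2])\gtrsim t^2$ and rigidity, because $t^3\ge K/N\gtrsim N^{\delta-1}$. Also $|z^\tau-z|\lesssim\tau(\rho+\tau)$ by (3.1). Hence
$$\Gamma(z)\lesssim(\tau/t)^4\,\Gamma(z^\tau),\qquad z^\tau\in\mathcal D(\tau).$$
So (3.4) holds on $\mathcal D(\tau')$ with $\Lambda=N^{c_2/4}$ and the trivial value $\Xi=N$.

Lemma 7 with $n=1$, where $\mu=0$, improves $\Xi$ to $\max(1,N^{-c_2/2}\Xi)$. After boundedly many repetitions, $\Xi=1$. Lemma 7 with $n=2$ then gives $\Lambda=1$ on $\mathcal D(\tau')$.

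After boundedly many such steps we have $\Lambda=\Xi=1$ on $\mathcal D(0)$. A final application of Lemma 7 proves the proposition. ∎

### 3.3 Consequences

From now on, $z_k=\gamma_k+iN^\delta\Delta_k$. By (2.1), $z_k\in\mathcal D(0)$ and $N^\delta\lesssim K(z_k)\lesssim N^{3\delta/2}$. Put $\xi_{ij}=u_i^*\tilde Hu_j$.

**Lemma 8.** Uniformly in all indices and in $A\in\mathcal A$,
$$
p_{kl}(A)\prec1,\tag{3.8}
$$
$$
N\tilde{\mathbb E}\,\xi_{ij}\xi_{i'j'}=\delta_{ij'}\delta_{ji'}+1_{\beta=1}\delta_{ii'}\delta_{jj'}+O_\prec(N^{-1/2}).\tag{3.9}
$$

For mean-field profiles, bounds of the type (3.8) are due to [CES3, CEH, ER, EHR].

*Proof.* By rigidity, $\Gamma(z_k)\ge\frac N{2K(z_k)}u_ku_k^*$ with overwhelming probability. Hence
$$|p_{kl}(A)|^2\lesssim N^{3\delta}\operatorname{tr}\Gamma(z_k)A\Gamma(z_l)A^*\prec N^{3\delta}.$$
Since $\delta$ is arbitrary, (3.8) follows.

For (3.9), apply (2.4) with $Y=u_ju_{i'}^*$ and $Y'=u_{j'}u_i^*$. In (2.5) we have $\sum_a|Y_{aa}|\le1$, and $\operatorname{tr}Y'S_a\prec N^{-3/2}$ by (3.8). If $\beta=1$, the second sum in (2.4) has the same form with the indices permuted, up to diagonal terms of total size $\prec N^{-2}$. This proves (3.9) when $\beta=1$ or $S'=0$.

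In the remaining complex case, it suffices to show that $Nu_k^*A\bar u_l\prec1$ whenever $\|A\|_2\le1$. The second sum in (2.4) is then $\prec N^{-3/2}$. As above, this follows from the bound
$$\operatorname{tr}\big(\Gamma(z)A\,\Gamma(z')^TB\big)\prec1\quad\text{on }\mathcal D(0),\qquad \|A\|_2,\|B\|_2\le1 .$$
We apply the preceding argument to this chain, in which letters at the second position are transposed. The only new term is $\tilde{\mathbb E}\operatorname{tr}\tilde HY\tilde H^TY'$, which is given by (2.4) with $s$ and $s'$ exchanged. This has two effects.

* In (3.3) and in $\mu$, the matrix $S$ is replaced by $S'^T$. Since $\|S'\|\le1-c_0$, the new $\mu$ is bounded and Lipschitz without any trace condition.
* In Lemma 7, we assume $\|\Gamma(z)^{1/2}A(\Gamma(z')^T)^{1/2}\|_2\prec\Lambda$ for all $\|A\|_2\le1$. We already know (3.5) with $\Xi=1$. When both positions are differentiated in (iv), the term $N^{-1}\operatorname{tr}Y\operatorname{tr}Y'$ is absent, and $S_a$ is replaced by a diagonal matrix formed from a row or column of $S'$. Thus the bound on $\operatorname{tr}Y$ is needed only for $q=2$, and the bound on $\operatorname{tr}YB$ only for $q=1$. These, and the first line of (3.6), follow from the factorization in Step 1.

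The other estimates and the induction on $\tau$ are unchanged. ∎

## 4. Small gaps are unlikely

Let $\operatorname{gap}_k=\min_{j\ne k}|\lambda_j-\lambda_k|$.

**Lemma 9.** For fixed $\alpha\in(0,1/4]$, we have $\mathbb P(\operatorname{gap}_k\le N^{-1-\alpha})\prec N^{-\alpha}$ uniformly in $k$.

*Proof.* Put $\zeta=N^{-1-\alpha}$ and
$$
\theta(x)=\frac{\zeta}{\pi(x^2+\zeta^2)},\qquad W(x)=\frac{\Delta_k^2}{(x-\gamma_k)^2+\Delta_k^2}.
$$
Then $|W'|\le W/\Delta_k$ and $W*\theta\le2W$. Moreover,
$$\sum_jW(\lambda_j)\le(\operatorname{Im}z_k)\operatorname{tr}\operatorname{Im}G(z_k)\prec K(z_k)$$
for every $\delta$, so $\sum_jW(\lambda_j)\prec1$. Define the antisymmetric function
$$
\psi(x,y)=\iint W(E)W(E')\operatorname{sgn}(E-E')\,\theta(x-E)\theta(y-E')\,dE\,dE'.
$$
It satisfies $|\psi|+\zeta|\nabla\psi|\lesssim W(x)W(y)$. Integrating by parts in $E$ gives
$$
\partial_x\psi=\psi_++O\Big(\frac{W(x)W(y)}{\Delta_k}\Big),\qquad \psi_+(x,y)=2\int W(E)^2\theta(x-E)\theta(y-E)\,dE\ge0.\tag{4.1}
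$$
Let $f(x)=\sum_j\psi(x,\lambda_j)$ and
$$
\mathcal V=f(H)=\iint W(E)W(E')\operatorname{sgn}(E-E')\,\theta(H-E)\operatorname{tr}\theta(H-E')\,dE\,dE'.
$$

By delocalization and (2.3), simultaneously in $E$,
$$G_{cd}(E+i\zeta)\prec N^\alpha,\qquad \theta(H-E)_{cd}\prec N^{-1}\operatorname{tr}\theta(H-E).$$
Since $\pi\theta(H-E)=\operatorname{Im}G(E+i\zeta)$, formula (3.7) and the Taylor series argument in (i) give
$$\bar D^r_{ab}\,\theta(H-E)_{cd}\prec N^{r\alpha-1}\operatorname{tr}\theta(H-E)\qquad(r\ge0).$$
Hence $\bar D^2_{ab}\mathcal V_{ab}\prec N^{2\alpha-1}\le N^{-1/2}$. Also $\operatorname{tr}H\mathcal V\prec1$. By Lemma 4, $\mathbb E\operatorname{tr}\tilde H\partial_{\tilde H}\mathcal V\prec1$.

Write $f[x,y]$ for the divided difference. First-order perturbation theory and the identity $(\partial_x+\partial_y)\psi(x,x)=0$ give
$$
\operatorname{tr}\tilde H\partial_{\tilde H}\mathcal V=\sum_{i\ne j}\Big(f[\lambda_i,\lambda_j]\,|\xi_{ij}|^2+\partial_y\psi(\lambda_i,\lambda_j)\,\xi_{ii}\xi_{jj}+\partial_x\psi(\lambda_i,\lambda_j)\,\xi_{ii}^2\Big).
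$$
We take $\tilde{\mathbb E}$ and bound the three sums from below, using (3.9).

* We have $|f|\prec W$, and the negative part of $f'$ is $\prec W/\Delta_k$. The function $W$ changes by a bounded factor over distance $\Delta_k$. So the negative part of $f[x,y]$ is $\prec(W(x)+W(y))/(|x-y|+\Delta_k)$. By (2.3), the negative part of the first sum is $\prec1$.
* The second sum is $\prec N^{-3/2}/\zeta\le1$.
* In the third sum, $\tilde{\mathbb E}\xi_{ii}^2\asymp1/N$ with overwhelming probability, and the error term of (4.1) contributes $\prec1/(N\Delta_k)\le1$.

It follows that $\mathbb E\sum_{i\ne j}\psi_+(\lambda_i,\lambda_j)\prec N$. If $\operatorname{gap}_k\le\zeta$ and $|\lambda_k-\gamma_k|\le N^\varepsilon\Delta_k$, this sum is $\gtrsim N^{-4\varepsilon}/\zeta$. Markov's inequality concludes the proof. ∎

## 5. Rotating two nearby eigenvectors

Fix $\alpha=1/24$. For $k\ne l$, let $\mathcal X$ be the derivation defined by
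$$
\mathcal Xu_k=u_l,\qquad \mathcal Xu_l^*=-u_k^* .
$$
If $\beta=2$, it annihilates every other $u_j$ and $u_j^*$. If $\beta=1$, we have $u_j^*=u_j^T$, so that also $\mathcal Xu_l=-u_k$ and $\mathcal Xu_k^*=u_l^*$; the other eigenvectors are annihilated. Below, "phase" means sign when $\beta=1$.

**Proposition 10.** Let $0<|k-l|\le N^\alpha$. Suppose that $\Phi$ has one of the following forms:

* a product of a fixed number of overlaps with observables in $\mathcal A$, such that $\Phi\,u_lu_k^*$ does not depend on the phases of the eigenvectors;
* $p_{lk}(A)\,\varphi(p_{kk}(A))$, where $A\in\mathcal A$ is Hermitian and $\|\varphi\|_{C^2}\lesssim1$.

Then $\mathbb E\,\mathcal X\Phi\prec N^{-\alpha}$.

*Proof.* Let $J$ be the set of indices occurring in $\Phi$; it contains $k$ and $l$. Put $\zeta=N^{-1-\alpha}$. Choose a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty]$. Define
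$$
Q_j=\sum_{i\ne j}\frac{\zeta^2}{(\lambda_i-\lambda_j)^2},\qquad \chi=\prod_{j\in J}\chi_0(Q_j),\qquad \mathcal V=\chi\,(\lambda_k-\lambda_l)\,\Phi\,u_lu_k^* .
$$
By (2.3), $Q_j\prec\zeta^2(N^2+\operatorname{gap}_j^{-2})$. Lemma 9, with exponents slightly below $\alpha$, gives
$$\mathbb P(\chi\ne1)\prec N^{-\alpha}.\tag{5.1}$$
On the support of $\chi$ we have $\operatorname{gap}_j\ge\zeta$ for $j\in J$. Hence $\mathcal V$ is a well-defined $C^2$ function of $H$ with polynomially bounded derivatives. By orthogonality, $\operatorname{tr}H\mathcal V=0$. By rigidity, $\lambda_k-\lambda_l\prec N^{-2/3+\alpha}$.

**Step 1: the remainder.** We show that
$$
\bar D^2_{ab}\mathcal V_{ab}\prec N^{-5/3+3\alpha}.\tag{5.2}
$$
Let $\|Y\|_*=\sum_{i,j}|u_i^*Yu_j|$, and let $U$ lie in the complexification of $\mathcal H_{ab}$. By delocalization and (2.3), the following holds on one overwhelming event: if $\operatorname{dist}(w,\operatorname{spec}H)\ge r$ and $r\le1/N$, then
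$$
\|G(w)(UG(w))^q\|_*\le\frac{N^\varepsilon}r\Big(\frac{N^{2\varepsilon}\|U\|}{Nr}\Big)^q\qquad(q\ge0).\tag{5.3}
$$

First take $r=N^{-5/4}$ and $U\in\mathcal H_{ab}$ with $\|U\|\le N^{-1/2+\varepsilon}$. The Neumann series converges, so $\operatorname{spec}(H+U)$ lies in the $r$-neighbourhood of $\operatorname{spec}H$. Each component of this neighbourhood has length $\prec r$, because intervals of length $1/N$ contain $\prec1$ eigenvalues. By continuity in $U$, each eigenvalue moves by $\prec r$, which is much less than $\zeta$. So if $\operatorname{gap}_j(H)<\zeta/2$ for some $j\in J$, then $\mathcal V$ vanishes near every such $H+U$, and (5.2) is trivial.

Otherwise, apply (5.3) on the annuli $\zeta/8\le|w-\lambda_j|\le\zeta/4$, $j\in J$, for complex $U$ with $\|U\|\le N^{-\alpha-4\varepsilon}$. The Riesz projection $P_j(U)$ is holomorphic and has rank one, and $\|P_j(U)-u_ju_j^*\|_*=o(1)$. Its eigenvalue satisfies $|\lambda_j(U)-\lambda_j|\le\zeta/8$. The vectors
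$$
\frac{P_j(U)u_j}{(u_j^*P_j(U)u_j)^{1/2}},\qquad \frac{u_j^*P_j(U)}{(u_j^*P_j(U)u_j)^{1/2}}
$$
are holomorphic in $U$. For Hermitian $U$ they are a unit eigenvector and its adjoint. Their coefficients in the eigenbasis of $H$ have bounded $\ell^1$ norm. By (2.2) and (3.8), their entries are therefore $\prec N^{-1/2}$, and the overlaps formed from them are $\prec1$. Finally,
$$
Q_j(U)=\frac{\zeta^2}{2\pi i}\oint_{|w-\lambda_j|=\zeta/4}\frac{\operatorname{tr}(H+U-w)^{-1}}{(w-\lambda_j(U))^2}\,dw\prec1 .
$$
By Cauchy's estimates, each derivative of these quantities costs a factor $O(N^{\alpha+4\varepsilon})$. The chain rule gives (5.2). Lemma 4 now yields
$$
N\,\mathbb E\operatorname{tr}\tilde H\partial_{\tilde H}\mathcal V\prec N^{-1/6+3\alpha}=N^{-\alpha}.\tag{5.4}
$$

**Step 2: the main term.** Write $\partial=\partial_{\tilde H}$. On the support of $\chi$, for $j\in J$ and with a suitable local choice of phases,
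$$
\partial\lambda_j=\xi_{jj},\qquad \partial u_j=\sum_{i\ne j}\frac{\xi_{ij}\,u_i}{\lambda_j-\lambda_i},\qquad \partial Q_j=-2\zeta^2\sum_{i\ne j}\frac{\xi_{ii}-\xi_{jj}}{(\lambda_i-\lambda_j)^3}.
$$
Thus $\operatorname{tr}\tilde H\partial\mathcal V$ is a quadratic form in the $\xi_{ij}$. By (2.3) and (3.8), the absolute sum of its coefficients is
$$\prec1+|\lambda_k-\lambda_l|/\zeta\prec N^{1/3+2\alpha}.$$
In computing $N\tilde{\mathbb E}\operatorname{tr}\tilde H\partial\mathcal V$, we may therefore keep only the Kronecker deltas in (3.9), at a cost $\prec N^{-1/6+2\alpha}$.

Derivatives of $\chi\,(\lambda_k-\lambda_l)$ produce the monomials $\xi_{ii}\xi_{kl}$. Derivatives of the factor $u_lu_k^*$ produce the monomials $\xi_{ki}\xi_{il}$. The Kronecker deltas vanish for both types, because $k\ne l$.

The remaining term is $\chi\,(\lambda_k-\lambda_l)\,\xi_{kl}\,\partial\Phi$. The Kronecker deltas turn $(\lambda_k-\lambda_l)\xi_{kl}\,\partial u_j$ into
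$$\delta_{jk}u_l-1_{\beta=1}\delta_{jl}u_k=\mathcal Xu_j,$$
and they likewise turn $(\lambda_k-\lambda_l)\xi_{kl}\,\partial u_j^*$ into $\mathcal Xu_j^*$. Hence
$$
N\tilde{\mathbb E}\operatorname{tr}\tilde H\partial\mathcal V=\chi\,\mathcal X\Phi+O_\prec(N^{-2\alpha}).
$$
Since $\mathcal X\Phi\prec1$, the proposition follows from (5.1) and (5.4). ∎

## 6. Proofs of the main results

### Proof of Theorem 1

**Weights.** Take $\delta=\alpha/3=1/72$. Write $\Gamma(z_k)=N\sum_l\omega_{kl}\,u_lu_l^*$, and introduce deterministic weights $\omega^0_{kl}$:
$$
\omega_{kl}=\frac{t(z_k)}{N|\lambda_l-z_k|^2},\qquad \omega^0_{kl}=\frac{t(z_k)\,1_{|l-k|\le N^\alpha}}{N|\gamma_l-z_k|^2}.
$$
We claim that
$$
\omega^0_{kl}\lesssim N^{-\delta},\qquad \sum_l|\omega_{kl}-\omega^0_{kl}|\prec N^{-\delta/2},\qquad \sum_l\omega^0_{kl}-1\prec N^{-\delta/2}.\tag{6.1}
$$
The first bound holds because $\omega^0_{kl}\le1/K(z_k)$.

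For the second, the spacing of the quantiles gives
$$|\gamma_l-z_k|\gtrsim\Delta_k\big(|l-k|^{2/3}+N^\delta\big),\qquad \Delta_l\le\Delta_k(1+|l-k|)^{1/3}.$$
So $\Delta_l\lesssim N^{-\delta/2}|\gamma_l-z_k|$, and replacing $\lambda_l$ by $\gamma_l$ causes a relative error $\prec N^{-\delta/2}$. If $|l-k|>N^\alpha$, then $|\lambda_l-z_k|\gtrsim N^{2\delta}\Delta_k$ with overwhelming probability. With $z'=\gamma_k+iN^{2\delta}\Delta_k$, the total weight of these indices is at most a constant times
$$\frac{t(z_k)}{t(z')}\cdot\frac1N\operatorname{tr}\Gamma(z')\prec N^{-\delta/2},$$
by (2.1). This proves the second bound. The third follows from it, because $\sum_l\omega_{kl}=N^{-1}\operatorname{tr}\Gamma(z_k)=1+O_\prec(N^{-\delta/2})$.

**Wick formula.** The product $\Pi=\prod_jp_{k_jl_j}(A_j)$ has $2n$ slots occupied by eigenvectors, of which $n$ are starred. Call two slots *compatible* if they carry the same index and, when $\beta=2$, exactly one of them is starred. If there is no perfect matching into compatible pairs, both expectations in the theorem vanish by phase symmetry. Otherwise $\Pi$ does not depend on the phases.

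Choose a slot, starred if $\beta=2$, and let $k$ be its index. Let $l$ be an unused index with $|l-k|\le N^\alpha$. Let $\Phi$ be $\Pi$ with the index of the chosen slot changed to $l$. Proposition 10 gives
$$
\mathbb E\Pi=\sum_{\text{compatible partners}}\mathbb E\big[\Pi\text{ with the chosen slot and its partner both changed to }l\big]+O_\prec(N^{-\alpha}).
$$
Average this over $l$ with the weights $\omega^0_{kl}$. Then repeat with a slot that has not yet been paired, always choosing the new index different from all original and previously chosen indices. After $n$ steps, each compatible matching has appeared exactly once.

By (3.8) and (6.1), we may restore the boundedly many excluded values of each new index, and then replace $\omega^0$ by $\omega$, at a cost $\prec N^{-\delta/2}$. Each pair with original index $k$ now sums to $\Gamma(z_k)$. A matching $\pi$ arranges the $n$ overlaps into cycles, so
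$$
\mathbb E\Pi=\sum_\pi\mathbb E\prod_{\text{cycles of }\pi}\operatorname{tr}\big(\Gamma(z_{i_1})B_1\cdots\Gamma(z_{i_r})B_r\big)+O_\prec(N^{-\delta/2}).
$$
Here $i_1,\dots,i_r$ are the original indices of the pairs along the cycle, and $B_1,\dots,B_r$ are its observables. For $\beta=1$, an observable is transposed if the cycle traverses it backwards.

**Comparison with the Gaussian forms.** By the Gaussian Wick theorem, the second expectation in Theorem 1 is the same sum with every $\Gamma$ replaced by $I$ and every $A_j$ by $A_j^{k_jl_j}$. We compare the two sums cycle by cycle, using Proposition 5.

* For $r=1$, both $\mu$ and the Gaussian trace vanish.
* For $r=2$, both overlaps have the same unordered pair of indices $\{k,l\}$. Since $|m(z_k)-m(\gamma_k+i0)|\lesssim N^{-1/4}$, up to an error $O(N^{-1/4})$ the value of $\mu$ is
$$\operatorname{tr}B_1B_2+d_{B_1}\cdot\big(\Theta_{\gamma_k,\gamma_l}(S)-1\big)d_{B_2}=\operatorname{tr}B_1^{kl}B_2^{kl}.$$
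* For $r\ge3$, we have $\mu=\operatorname{tr}B_1\cdots B_r$. By (1.2), this differs from the Gaussian trace by $O(N^{-1/2})$.

All these traces are bounded. The theorem follows with $c=c_2/2$, which is an absolute constant. ∎

### Proof of Theorem 2

Normalize $\|A\|_2=1$, so that $\sigma\asymp1$, and omit $A$ from the notation for overlaps. By Stein's lemma [CGS, Lemma 2.4], the Wasserstein distance is bounded by a constant times
$$
\sup_{\|\varphi\|_{C^2}\le1}\big|\mathbb E\big[\sigma^2\varphi'(p_{kk})-p_{kk}\varphi(p_{kk})\big]\big|.\tag{6.2}
$$
For $\Phi=p_{lk}\varphi(p_{kk})$ we have
$$
\mathcal X\Phi=(p_{ll}-p_{kk})\varphi(p_{kk})+\tfrac2\beta|p_{kl}|^2\varphi'(p_{kk}).
$$
Let $L$ be a set of $\lfloor N^\alpha\rfloor$ indices $l$ with $0<|l-k|\le N^\alpha$, and put $R_l=\frac2\beta|p_{kl}|^2-\sigma^2$. Averaging Proposition 10 over $L$ bounds (6.2) by
$$
\mathbb E\Big|\frac1{|L|}\sum_{l\in L}p_{ll}\Big|+\mathbb E\Big|\frac1{|L|}\sum_{l\in L}R_l\Big|+O(N^{-\alpha/2}).
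$$
For $l\in L$ we have $\|A^{kl}-A^{kk}\|_2\lesssim|\gamma_k-\gamma_l|\lesssim N^{-1/2}$. By Theorem 1, $p_{ll}$ and $R_l$ have bounded second moments. For distinct $l,l'\in L$, Theorem 1 and (1.2) also give $\mathbb Ep_{ll}p_{l'l'}=O(N^{-c})$ and
$$
\mathbb ER_lR_{l'}=\frac4{\beta^2}\operatorname{Var}\big(\|A^{kk}g_k\|^2\big)+O(N^{-c})\lesssim\operatorname{tr}(A^{kk})^4+N^{-c}\lesssim\|A\|^2+N^{-c}.
$$
Cauchy–Schwarz proves the distance bound, with $c/2$ in place of $c$.

The $r$th cumulant of $g_k^*A^{kk}g_k$ is $(2/\beta)^{r-1}(r-1)!\operatorname{tr}(A^{kk})^r$. If $\|A\|\to0$, these tend to zero for $r\ge3$, so Theorem 1 gives convergence of all moments.

Conversely, every moment of $p_{kk}/\sigma$ is bounded by Theorem 1. Convergence in law to $\mathcal N(0,1)$ therefore forces the fourth cumulant to tend to zero. Then $\|A^{kk}\|\to0$, and $\|A\|\to0$ by (1.2). ∎

### Proof of Corollary 3

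For $A=P-r/N$ we have $\|A\|_2^2=r_*(1-r_*/N)$ and $\frac12\le\|A\|\le1$. So Theorem 2 gives the criterion and the rate.

Also $\|d_A\|_1\le2r_*$, which implies $|d_A\cdot Sd_A|+\|Sd_A\|_2^2\lesssim r_*^2/N$. Since $\Theta_{E,E}(x)=1+E^2x+O(x^2)$ for $|x|\le1-c_0$, we get $\|A^{kk}\|_2^2=r_*+O(r_*^2/N)$. ∎
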